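\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\1}{\mathbf 1}
\newcommand{\A}{\mathcal A}
\newcommand{\Pp}{\mathsf P}
\newcommand{\Rr}{\mathsf R}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Tr}{Tr}

\title{Gaussian fluctuations of the octahedron recurrence\\ with GUE boundary data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the fluctuations of the tropical octahedron recurrence on a
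simplex of any dimension, started from independent GUE minor processes of
size $n$. This field contains the GUE hive of Narayanan, Sheffield and Tao
and the tetrahedral field of Narayanan. Its values have order $n^2$, and
those authors showed that their variance is $o(n^4)$. We prove that the
centered values, divided by $n$, converge jointly to a Gaussian field. The
limiting variance at a point is
\[
 \frac1\pi\iint(\sin\varphi-\varphi\cos\varphi)\,dt\,dx,
\]
where $\sin^2(\varphi/2)$ is the density of the unique maximizer of an
explicit concave functional. The proof rests on a variational principle for
exponential moments of both signs. Convexity lets us pass differentiability
of these moments from one exactly solved eigenvalue problem to every value of
the recurrence.
\end{abstract}

\tableofcontents

\section{Introduction}

Fix $d\ge1$ and put
$\Delta(n)=\{(q_0,\dots,q_{d+1})\in\Z_{\ge0}^{d+2}:\sum_iq_i=n\}$.
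A real function $h$ on $\Delta(n)$ obeys the \emph{tropical octahedron
recurrence} if, for $z\in\Delta(n-2)$ and $i<j<k<l$,
\begin{equation}\label{eq:rec}
 h_{z+e_i+e_k}+h_{z+e_j+e_l}
 =\max\{h_{z+e_i+e_j}+h_{z+e_k+e_l},\ h_{z+e_i+e_l}+h_{z+e_j+e_k}\}.
\end{equation}
Such a function is determined by its values on the fan of $d$ triangular
panels formed by the points
\[
 [i,j]_r=(n-j)e_0+(j-i)e_r+ie_{r+1},\qquad 0\le i\le j\le n,\quad 1\le r\le d.
\]
Let $M_1,\dots,M_d$ be independent $n\times n$ GUE matrices, with density
proportional to $\exp(-\frac12\Tr M^2)$. Fix $\ell_1,\dots,\ell_d>0$ and set
$X_r=\ell_r\sqrt n\,M_r$. We write $h_n$ for the solution of \eqref{eq:rec}
with
\begin{equation}\label{eq:data}
 h_n([i,j]_r)=\sum_{s<r}\Tr X_s^{[j]}+\sum_{l\le i}\lambda_l(X_r^{[j]}),
\end{equation}
where $X^{[j]}$ is the leading $j\times j$ block and
$\lambda_1\ge\lambda_2\ge\cdots$ are its eigenvalues.

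For $d=2$, the restriction of $h_n$ to the face $q_0=0$ is the GUE hive of
Narayanan, Sheffield and Tao \cite{NST}. This is a random Knutson--Tao hive
\cite{KT} whose sides are distributed as the spectra of $X_1$, $X_2$ and
$X_1+X_2$. For $d=3$ the same restriction is the tetrahedral field of
Narayanan \cite{NarOct}. (Those papers add a deterministic function of $q_0$
to \eqref{eq:data}. It passes unchanged through the recurrence and vanishes
when $q_0=0$.)

It was shown in \cite{NST} that the hive values have variance $o(n^4)$, and in
\cite{NarLimit} that $n^{-2}h_n$ has a deterministic limit on the hive. Both
results are extended to the tetrahedron in \cite{NarOct}. On the boundary of
the hive the values are sums of eigenvalues, and their fluctuations are
classical. In the interior they are maxima over exponentially many tilings,
and we know of no earlier limit law for them. Our main result supplies this
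law for every $d$.

\subsection*{The fluctuation theorem}

Put $\tau_r=\ell_{r+1}^2+\dots+\ell_d^2$ and $T=\tau_0$. The intervals
$[\tau_r,\tau_{r-1})$ partition $[0,T)$, and we call the $r$-th one
\emph{slab} $r$. For a vector $q$ put
\[
 b_q=q_1+\dots+q_{d+1},\qquad
 k_q(t)=q_{r+1}+\dots+q_{d+1}\quad\text{for $t$ in slab $r$},
\]
and $k_q(T)=k_q(T-)$. A point $q$ of the unit simplex is \emph{regular} if
$q_1>0$ and $q_{d+1}>0$, so that $0<k_q<b_q$. All interior points of the hive
and of the tetrahedron are regular.

A \emph{profile} for $q$ is a function $f(t,x)$ on
$\Omega_q=[0,T]\times[0,b_q]$ which is nondecreasing in $t$, nonincreasing and
$1$-Lipschitz in $x$, and satisfies $f(t,0)=k_q(t)$ and $f(t,b_q)=0$. Profiles
form a compact convex subset $\A_q$ of $L^1$. Being monotone in each variable,
a profile is differentiable almost everywhere \cite{CC}. Its \emph{slope} is
\[
 \nabla f=(J,\rho):=(\partial_tf,-\partial_xf)\in K:=[0,\infty)\times[0,1].
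\]
We call $J$ the current and $\rho$ the density. Slopes in the interior
$K^\circ$ are \emph{liquid}, and the two corners $(0,0)$ and $(0,1)$ are
\emph{frozen}. Define
\begin{gather}
 \sigma(J,\rho)=2\sqrt{J\rho(1-\rho)},\qquad
 \mathcal S(f)=\int_{\Omega_q}\sigma(\nabla f),\notag\\
 v(\rho)=\frac{\sin\varphi-\varphi\cos\varphi}{\pi}
 \quad\text{for }\rho=\sin^2\frac\varphi2,\quad 0\le\varphi\le\pi.
 \label{eq:v}
\end{gather}

\begin{theorem}[Central limit theorem]\label{thm:main}
There is a bounded function $c:K\times K\to\R$, independent of $d$ and of the
$\ell_r$, with the following properties. For each regular $q$, let
$q^{(n)}\in\Delta(n)$ satisfy $q^{(n)}/n\to q$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The functional $\mathcal S$ has a unique maximizer $f_q$ in $\A_q$, and
$n^{-2}\E h_n(q^{(n)})\to\mathcal S(f_q)$.
\item For any finite set of regular points, jointly in law and with all
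moments,
\[
 \boxed{\quad\frac{h_n(q^{(n)})-\E h_n(q^{(n)})}{n}\longrightarrow\mathcal G(q),\quad}
\]
where $\mathcal G$ is the centered Gaussian field with
\begin{equation}\label{eq:cov}
 \Cov(\mathcal G(q),\mathcal G(q'))=\int_{[0,T]\times[0,1]}c(\nabla f_q,\nabla f_{q'}).
\end{equation}
Here profiles are extended by zero above their domains.
\item If $\rho_q$ is the density of $f_q$, then
\begin{equation}\label{eq:var}
 \boxed{\quad\Var\mathcal G(q)=\int_{\Omega_q}v(\rho_q)>0.\quad}
\end{equation}
\end{enumerate}
\end{theorem}

Part (i) identifies the object in terms of which the fluctuations are
expressed. Parts (ii) and (iii) are the subject of the paper. The function $c$
is the covariance per unit area of two local optimization problems, defined in
\eqref{eq:c}. Thus each small region contributes independent noise, and the
law of this noise depends only on the local slopes.

\subsection*{The pressure}

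For a random variable $U$ put
\[
 \Pp_\theta(U)=\frac1\theta\log\E e^{\theta U},\qquad \Pp_0(U)=\E U,\qquad
 \Rr_\theta(U)=\Pp_\theta(U)+\Pp_{-\theta}(U)-2\E U.
\]
We call $\Pp_\theta$ the \emph{pressure}. It is monotone in $U$ and additive
over independent summands.

We represent $h_n(q)$ as a convex function of Brownian motions. For such a
function the pressure is convex in $\theta$. It follows that, if
$\lim n^{-2}\Pp_\theta(U)$ is differentiable at $\theta=0$, then any convex
minorant of $U$ whose mean is correct to order $n^2$ also reproduces the
fluctuations of $U$ to order $n$. Minorants that are sums of independent terms
are easy to construct, so the whole problem is to prove this
differentiability.

For this we express the limiting pressure as a supremum of integrals of a
local pressure. The sum of the largest half of the GUE eigenvalues is one
instance of that formula. Its pressure can be controlled by matrix
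perturbation theory, and its optimal profile, which we find in closed form,
takes every density in $(0,1)$. A kink in the local pressure would therefore
be visible in the GUE, where there is none.

\subsection*{Dependence on earlier work}

The model comes from \cite{NST,NarOct}, but we use none of their estimates.
Our variational problem concerns paths in Brownian noise, and differs from the
lozenge problem of \cite{NarLimit,NarOct}. The cutting and patching scheme
goes back to Cohn, Kenyon and Propp \cite{CKP}. Sj\"ostrand \cite{Sjo} proved
a related law of large numbers for many increasing subsequences.

Part~I uses the Brownian description of GUE minors \cite{Bar,BH}, and the
standard construction of solutions of \eqref{eq:rec} from positive
configurations of flags \cite{FG}. Convexity of the pressure in $\theta$ is
due to W.-K. Chen \cite{Chen}. We derive it from the control formula of
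Bou\'e--Dupuis and Borell \cite{BD,Bor,Leh}, which we also need elsewhere.

Part~II uses the tropical representation of the plactic monoid \cite{JK}. The
stationary tableau in Proposition~\ref{prop:upper} is the carrier of the
randomized box--ball system \cite{KLO}. The only fluctuation result for random
matrices that we import is Johansson's variance formula \cite{Joh}. For $d=1$
and a single point, the limit law in Theorem~\ref{thm:main} is known
\cite{BPZ}.

\subsection*{Organization}

Part~I rewrites the recurrence as a linear program and proves the variational
principle for its pressure. Part~II computes the local pressure to first order
in $\theta$ and deduces Theorem~\ref{thm:main}.

\part{The variational principle for the pressure}

\section{Setup, terminology, and the main theorem}

Let $B_1,B_2,\dots$ be independent standard Brownian motions. A \emph{box} is
a set $Q=[t_0,t_1]\times\{j_0,\dots,j_1\}$, with area
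$|Q|=(t_1-t_0)(j_1-j_0)$. Its boundary consists of the points with
$t\in\{t_0,t_1\}$ or $j\in\{j_0,j_1\}$. A \emph{configuration} on $Q$ is a
real function $H$, nondecreasing in $t$, such that
\[
 \eta_j(t):=H(t,j-1)-H(t,j)\in[0,1].
\]
Its \emph{weight} is
\[
 W_Q(H)=\sum_{j_0<j\le j_1}\int_{t_0}^{t_1}\eta_j\,dB_j.
\]
The integrals are defined pathwise, because $\eta_j$ has bounded variation.
Configurations form a convex set, the weight is linear in $H$, and boxes with
disjoint interiors use independent noise.

For $q\in\Delta(n)$, let $\mathcal C_n(q)$ be the set of configurations on
$[0,nT]\times\{0,\dots,b_q\}$ with $H(t,0)=k_q(t/n)$ and $H(t,b_q)=0$.
For $a=(J,\rho)\in K$, put $L_a(t,j)=Jt-\rho j$ and
\[
 Y_Q(a)=\sup\{W_Q(H):H=L_a\text{ on the boundary of }Q\}.
\]
The law of $Y_Q(a)$ is invariant under translation of $Q$. We write $Y_R(a)$
when $Q$ is a square of integer side $R$. If $a\notin K^\circ$, the only
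competitor is $L_a$. Finally, let $\A_q^\circ$ be the set of profiles whose
slope is liquid almost everywhere.

\begin{theorem}[Main theorem of Part~I]\label{thm:I}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item Jointly in $q\in\Delta(n)$, the field $h_n(q)$ has the law of
$\sup\{W(H):H\in\mathcal C_n(q)\}$.
\item For $\theta\in\R$ and $a\in K$, as both sides of $Q$ tend to infinity,
\[
 |Q|^{-1}\Pp_\theta(Y_Q(a))\longrightarrow
 \psi_\theta(a):=\sup_{Q'}|Q'|^{-1}\Pp_\theta(Y_{Q'}(a)).
\]
The function $\psi_\theta(a)$ is convex in $\theta$, and is concave and
continuous in $a\in K^\circ$. Moreover $0\le\psi_0\le C(1+J)$,
\begin{gather}
 \bigl|\psi_\theta-\psi_0-\tfrac12\theta\rho^2\bigr|\le\tfrac12|\theta|\rho(1-\rho),
 \label{eq:psibound}\\
 \psi_\theta(J,\rho)=\sqrt J\,\psi_{\theta/\sqrt J}(1,\rho)\qquad(J>0).
 \label{eq:scaling}
\end{gather}
\item If $q$ is regular and $q^{(n)}/n\to q$, then for every $\theta\in\R$,
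\[
 \boxed{\quad n^{-2}\Pp_\theta\bigl(h_n(q^{(n)})\bigr)\longrightarrow
 \Psi_q(\theta):=\sup_{f\in\A_q^\circ}\int_{\Omega_q}\psi_\theta(\nabla f).\quad}
\]
\end{enumerate}
\end{theorem}

\subsection*{Proof strategy}
Step~I proves (i), and Step~II collects the Gaussian inequalities. Step~III
proves (ii) and Step~IV proves (iii). The delicate case of (iii) is the upper
bound for $\theta<0$, where a union bound over profiles is not available. We
replace it by a minimax inequality and the convexity of the set of
configurations.

\section{Step I: The recurrence as a linear program}

\begin{proof}[Proof of Theorem~\ref{thm:I}(i)]
Let $\tilde h(q)$ be the supremum in the statement. We have
\begin{equation}\label{eq:floor}
 H=\int_0^1\lfloor H+u\rfloor\,du,
\end{equation}
and each $\lfloor H+u\rfloor$ is a configuration. Hence we may restrict the
supremum to integer $H$. The set $\{j:\eta_j(t)=1\}$ then gives the positions
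at time $t$ of nonintersecting paths that move upward, and $H(t,j)$ counts the
paths above level $j$. We order subsets of equal size componentwise. This is
the pointwise order of their height functions.

\emph{Initial values.} Let $q=[i,j]_r$. The slabs $s>r$ are empty. In the
slabs $s<r$ all of the first $j$ levels are occupied. Slab $r$ carries $i$
paths in $j$ levels, with no further constraint. By \cite{Bar,BH}, the maximal
weights of $i$ nonintersecting paths in the first $j$ levels, over a time
interval of length $n\ell_r^2$, have jointly in $i\le j\le n$ the law of
$\sum_{l\le i}\lambda_l(X_r^{[j]})$. Since the slabs are independent,
$\tilde h$ has the law \eqref{eq:data} on the fan.

\emph{The recurrence.} Choose a time grid containing the points $n\tau_r$, and
a parameter $\beta>0$. Let $\mathsf L$ be the lower triangular $n\times n$
matrix with entries $1/(i-j)!$. Its minor with rows $I'$ and columns $I$ is
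positive if $I'\ge I$ and is zero otherwise. To a grid interval associate the
diagonal matrix with entries $e^{\beta\delta_j}$, where $\delta_j$ is the
increment of $B_j$. Let $g_r$ be the product of these matrices over slab $r$,
with later times on the left, and with a factor $\mathsf L$ before, between
and after them. Write $e_{[m]}=e_1\wedge\dots\wedge e_m$, and let $Z(q)$ be
the coefficient of $e_{[b_q]}$ in
\[
 e_{[q_1]}\wedge g_1\bigl(e_{[q_2]}\wedge g_2(\cdots
 \wedge g_d\,e_{[q_{d+1}]})\bigr).
\]
The product $e_{[m]}\wedge e_I$ is either zero or $+e_{[m]\cup I}$. By
Cauchy--Binet, $Z(q)$ is therefore a sum of terms $e^{\beta W(H)}$ with
positive coefficients that do not depend on $\beta$. The configurations that
occur are exactly the integer $H\in\mathcal C_n(q)$ which are constant on the
grid intervals. Indeed, at the end $t$ of a slab carrying $k$ paths, one can
pass from $H(t-,\cdot)$ to $H(t+,\cdot)$ through $\min(H(t+,\cdot),k)$, which
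leaves room at the bottom for the new paths.

Now form an $n$-row matrix with blocks of columns
$\mathrm{Id},\,g_1,\,g_1g_2,\dots,g_1\cdots g_d$, labelled $1,\dots,d+1$,
followed by a block labelled $0$ with columns $(-1)^{l-1}e_{n+1-l}$. Then
$Z(q)$ is the maximal minor that uses the first $q_i$ columns of block $i$.
The three-term Pl\"ucker relation gives
\[
 Z_{z+e_i+e_k}Z_{z+e_j+e_l}=Z_{z+e_i+e_j}Z_{z+e_k+e_l}+Z_{z+e_i+e_l}Z_{z+e_j+e_k},
\]
since this relation depends only on the cyclic order of the four blocks. Take
$\beta^{-1}\log$, let $\beta\to\infty$, and then refine the grid. Continuity
of the $B_j$ shows that $\tilde h$ satisfies \eqref{eq:rec}.

\emph{Uniqueness.} If $q$ is not on the fan, let $j$ and $l$ be the least and
greatest positive indices at which $q$ is nonzero. Then $l-j\ge2$. Relation
\eqref{eq:rec} with $i=0$ and $k=j+1$ expresses $h(q)$ through points at which
$(-q_0,\,l-j,\,q_j+q_l)$ is lexicographically smaller. So the fan determines
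the solution.
\end{proof}

From now on we identify $h_n$ with $\tilde h$.

\section{Step II: Convex functions of Gaussian noise}

Each functional below is a supremum of sums $\sum_j\int\zeta_j\,dB_j$ over a
family of integrands of uniformly bounded variation. It is convex in $B$, and
it is Lipschitz with constant $\sup\|\zeta\|_{L^2}$. Piecewise linear
interpolation of $B$ approximates it, together with its exponential moments,
by convex functions of finitely many standard Gaussians with the same
Lipschitz bound. It therefore suffices to prove the next two lemmas for
functions of a standard Gaussian vector $G$.

We use the following control formula \cite{BD,Bor,Leh}. Realize $G$ as the
endpoint of a Brownian motion on $[0,1]$. For Lipschitz $U$ and $\theta>0$,
\begin{equation}\label{eq:control}
\begin{aligned}
 \Pp_\theta(U)&=\sup_u\E\Bigl[U\Bigl(G+\theta\!\int_0^1\!u\Bigr)
   -\frac\theta2\int_0^1\!|u|^2\Bigr],\\
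 \Pp_{-\theta}(U)&=\inf_u\E\Bigl[U\Bigl(G-\theta\!\int_0^1\!u\Bigr)
   +\frac\theta2\int_0^1\!|u|^2\Bigr],
\end{aligned}
\end{equation}
where $u$ ranges over adapted processes. In each case there is an optimal $u$,
the F\"ollmer drift, whose values lie in the closed convex hull of the range
of the gradient of $U$.

\begin{lemma}\label{lem:gauss}
Let $U,U_1,\dots,U_M$ be convex and $L$-Lipschitz, and let $Z$ be
$L'$-Lipschitz.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\Pp_\theta(U)$ is convex in $\theta$, and
$|\Pp_\theta(U)-\E U|\le|\theta|L^2/2$.
\item $|\Pp_\theta(U+Z)-\Pp_\theta(U)-\E Z|\le|\theta|L'(L+L')$.
\item With $w$ ranging over probability vectors,
\[
 \Pp_\theta\bigl(\max_iU_i\bigr)\le\max_w\Pp_\theta\Bigl(\sum_iw_iU_i\Bigr)+
 \begin{cases}\theta^{-1}\log M,&\theta>0,\\ 2L\sqrt M,&\theta\le0.\end{cases}
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The bound is Gaussian concentration. The first line of \eqref{eq:control}
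is a supremum of convex functions of $\theta$. After the substitution
$u'=\theta u$, the second line is the infimum over $u'$ of a jointly convex
function of $(u',\theta)$. So the pressure is convex on both half-lines. It is
smooth at $0$, and hence convex on $\R$.

(b) Use the optimal control for each of $U$ and $U+Z$ as a trial control for
the other. Both controls have norm at most $L+L'$.

(c) For $\theta>0$, bound $e^{\theta\max_iU_i}$ by $\sum_ie^{\theta U_i}$. For
$\theta\le0$, let $w$ attain the maximum, put $V=\sum_iw_iU_i$, and let
$\E'$ denote expectation under the law tilted by $e^{\theta V}$. The
first-order condition at $w$ says that $\E'(U_i-V)\le0$ for every $i$. Since
$\theta V$ is concave, the Brascamp--Lieb inequality \cite{BL} bounds the
tilted variance of $U_i-V$ by $4L^2$. Hence
$\E'(\max_iU_i-V)\le2L\sqrt M$. Jensen's inequality gives
$\Pp_\theta(\max_iU_i)\le\Pp_\theta(V)+\E'(\max_iU_i-V)$.
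\end{proof}

The next lemma converts estimates of order $n^2$ for the pressure into
estimates of order $n$ for the fluctuations.

\begin{lemma}[Convex minorants]\label{lem:touch}
Let $V\le U$ be convex Lipschitz functions and let $\theta>0$. Then
\begin{gather}
 \frac{\E U-\Pp_{-\theta}(U)}\theta\le\frac{\Var U}2\le\frac{\Pp_\theta(U)-\E U}\theta,
 \label{eq:sandwich}\\
 \Var(U-V)\le\frac{12}\theta\bigl(\Rr_\theta(U)+\E U-\E V\bigr).
 \label{eq:touch}
\end{gather}
\end{lemma}

\begin{proof}
The derivative of the pressure at $0$ is $\frac12\Var U$, so
\eqref{eq:sandwich} follows from convexity. Put $\eps=\E U-\E V$. Applying
\eqref{eq:sandwich} to $V$ and using
$\Pp_{\pm\theta}(V)\le\Pp_{\pm\theta}(U)$, we get
\[
 \frac{\E U-\Pp_{-\theta}(U)-\eps}\theta\le\frac{\Var V}2
 \le\frac{\Pp_\theta(U)-\E U+\eps}\theta.
\]
Thus $|\Var V-\Var U|\le2(\Rr_\theta(U)+\eps)/\theta$. The same bound holds
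with $V$ replaced by the convex minorant $(U+V)/2$. Now use
$\Var(U-V)=2\Var U+2\Var V-4\Var\frac{U+V}2$.
\end{proof}

\begin{lemma}[Small regions]\label{lem:small}
Let $A$ be a union of $|A|$ segments $[i,i+1]\times\{j\}$. Let $Z_A(\Lambda)$
be the supremum of $\sum_j\int\zeta_j\,dB_j$ over functions $|\zeta|\le1$,
supported in $A$, whose total variations in $t$ sum to at most $\Lambda$. Then
$Z_A(\Lambda)$ is $|A|^{1/2}$-Lipschitz and
\[
 \E Z_A(\Lambda)\le C(|A|+\Lambda)^{2/3}|A|^{1/3}.
\]
\end{lemma}

\begin{proof}
For a segment $e$, let $\omega_e$ be the $3$-variation norm of the Brownian
motion on $e$. It has finite moments \cite{FV}. By H\"older's inequality, the
integral of $dB$ over a union of $m$ subintervals of $e$ is at most
$m^{2/3}\omega_e$ in absolute value. Decomposing $\zeta$ into its level sets
and using Jensen's inequality gives
$|\int_e\zeta\,dB|\le C(1+\Lambda_e)^{2/3}\omega_e$, where $\Lambda_e$ is the
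variation of $\zeta$ on $e$. A second use of H\"older's inequality gives
$Z_A(\Lambda)\le C(|A|+\Lambda)^{2/3}(\sum_e\omega_e^3)^{1/3}$.
\end{proof}

To apply this lemma, note that for a configuration $H$ the total variation of
$\eta$ is at most $2\sum_j(H(t_1,j)-H(t_0,j))$.

\section{Step III: The local pressure}

\paragraph{Inserting local optimizers.}
Let $H$ be a configuration on a box, and cut the box along the grid
$R\Z\times R\Z$. Write $W(H)$ as the sum of the weights of the cells. On each
full square $Q$ where $H$ is affine, with slope $a$ say, replace $W_Q(H)$ by
$Y_Q(a)$. Call the result $V_R(H)$. It is a sum of independent convex
$R$-Lipschitz terms, one for each cell. It is also the supremum of the weights
of a family of configurations with the same boundary values as $H$.

\begin{proof}[Proof of Theorem~\ref{thm:I}(ii)]
We have $\E Y_Q(a)\ge\E W_Q(L_a)=0$, and Lemma~\ref{lem:small} gives
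$\E Y_Q(a)\le C(1+J)|Q|$ for large boxes. Tile a large box $Q$ by translates
of a fixed box $Q'$, and use $L_a$ on the remainder. This shows that
\[
 \liminf_Q|Q|^{-1}\Pp_\theta(Y_Q(a))\ge|Q'|^{-1}\Pp_\theta(Y_{Q'}(a)),
\]
which proves the convergence. Convexity in $\theta$ follows from
Lemma~\ref{lem:gauss}(a), and \eqref{eq:scaling} is Brownian scaling in $t$.

Every competitor for $Y_Q(a)$ has $\sum_j(\eta_j(t)-\rho)=0$ for all $t$.
Hence
\begin{equation}\label{eq:split}
 Y_Q(a)=\rho\sum_j\bigl(B_j(t_1)-B_j(t_0)\bigr)+\tilde Y_Q(a),
\end{equation}
where $\tilde Y_Q(a)$ is independent of the process $\sum_jB_j$. The squared
Lipschitz constant of $\tilde Y_Q(a)$ is at most
$\sup\sum_j\int(\eta_j-\rho)^2\le\rho(1-\rho)|Q|$. This gives
\eqref{eq:psibound}.

For concavity, let $a$ be the midpoint of $a_1,a_2\in K^\circ$. Let $z\ge0$ be
a periodic zigzag function of small amplitude, with slopes $\pm(a_1-a_2)/2$.
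On the unit square put
$g=L_a+\min(z,\,\eps\operatorname{dist}(\cdot,\partial))$. For small $\eps$
this is piecewise affine with liquid slopes, and it equals $L_a$ on the
boundary. As the amplitude tends to zero, each of $a_1,a_2$ is taken on an
area tending to $\frac12$. With $H(t,j)=ng(t/n,j/n)$ we have
$Y_n(a)\ge V_R(H)$. Letting $n\to\infty$ and then $R\to\infty$ gives
$\psi_\theta(a)\ge\int\psi_\theta(\nabla g)$. So $\psi_\theta$ is midpoint
concave on $K^\circ$. It is locally bounded, and hence concave and continuous
there.
\end{proof}

\paragraph{Continuity at fixed size.}
For each realization of the noise, $Y_R(a)$ is concave in $a$, and therefore
continuous on $K^\circ$. It is linear on the side $J=0$. By
Lemma~\ref{lem:gauss}(a), its pressure and its covariances are continuous on
each of these two sets.

\section{Step IV: Matching lower and upper bounds}

Fix a regular $q$, and abbreviate $b=b_q$, $k=k_q$, $b_n=b_{q^{(n)}}$,
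$k_n=k_{q^{(n)}}$ and $h_n=h_n(q^{(n)})$. For small $\varsigma>0$,
\begin{equation}\label{eq:fstar}
 f^*(t,x)=k(t)(1-x/b)+\varsigma\,t\,x(b-x)
\end{equation}
belongs to $\A_q^\circ$, and its density stays away from $0$ and $1$.

\subsection{The lower bound}

\begin{lemma}[Recovery]\label{lem:recover}
For $f\in\A_q$ there are profiles $g_\nu$, each affine on finitely many
triangles and with density in $(0,1)$, such that $\nabla g_\nu\to\nabla f$
almost everywhere. For each $\nu$ and all large $n$ there is
$H_{\nu,n}\in\mathcal C_n(q^{(n)})$ which is affine on the rescaled triangles.
On each triangle its current equals that of $g_\nu$, and its density converges
to that of $g_\nu$.
\end{lemma}

\begin{proof}
Divide each slab into a rectangular grid of mesh of order $1/\nu$, and cut
each rectangle along a diagonal. Interpolate $f$ affinely on the triangles,
using one-sided limits at the ends of the slab. Call the result $g$. The
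components of $\nabla g$ are difference quotients of $f$ along the axes, so
$g$ is a profile. As $\nu\to\infty$, $\nabla g\to\nabla f$ at the points where
$f$ is differentiable. With $\eps=1/\nu$, put
\begin{align*}
 g_\nu&=(1-\eps)g+\eps k(t)(1-x/b),\\
 H_{\nu,n}(nt,j)&=(1-\eps)n\,g(t,jb/b_n)
   +\bigl(k_n(t)-(1-\eps)nk(t)\bigr)(1-j/b_n).
\end{align*}
For large $n$ we have $q^{(n)}_r\ge(1-\eps)nq_r$ for every $r$, so
$H_{\nu,n}$ is nondecreasing in time. Its densities converge to those of
$g_\nu$, which lie in $(0,1)$ because $0<k<b$.
\end{proof}

Since $h_n\ge V_R(H_{\nu,n})$, and only $O(n)$ cells meet an edge of a
triangle,
\[
 \liminf_nn^{-2}\Pp_\theta(h_n)\ge\int R^{-2}\Pp_\theta\bigl(Y_R(\nabla g_\nu)\bigr).
\]
Take $f\in\A_q^\circ$, and let $R\to\infty$ and then $\nu\to\infty$. As
$\psi_\theta\ge-|\theta|/2$, Fatou's lemma gives the lower bound in
Theorem~\ref{thm:I}(iii).

\subsection{The upper bound}

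Let $\Omega^n=[0,nT]\times\{0,\dots,b_n\}$. For a configuration $H$ on
$\Omega^n$ put $f^H(t,x)=n^{-1}H(nt,\lfloor xb_n/b\rfloor)$. Define
\[
 U_n(f,\eps)=\sup\{W(H):0\le H\le n,\ \|f^H-f\|_{L^1(\Omega_q)}\le\eps\}.
\]
For a fixed profile $f$ and fixed $\eps$, this family is nonempty when $n$ is
large. In this subsection $C$ depends only on $\theta$ and $T$, and
$Z_A=Z_A(C_0n^2)$ for a large absolute constant $C_0$.

\begin{lemma}\label{lem:local}
For $f\in\A_q^\circ$ and $\delta>0$ there is $\eps>0$ such that
\[
 \limsup_nn^{-2}\Pp_\theta(U_n(f,\eps))\le\int\psi_\theta(\nabla f)+\delta.
\]
\end{lemma}

\begin{proof}
Fix a small $\mu>0$. Choose a compact $K_0\subset K^\circ$ which contains
$\nabla f$ outside a set of area $\mu$. Let $\eps'=c_0\mu^2$, where $c_0$ is
small in terms of $K_0$. Apply Vitali's covering theorem at the points where
$f$ is differentiable with slope in $K_0$, and which are Lebesgue points of
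$J$ and of $\psi_\theta(\nabla f)$. We obtain finitely many disjoint squares
$S_i$, with sides $s_i$ and central slopes $a_i=(J_i,\rho_i)\in K_0$, such
that:
\begin{itemize}
\item they cover $\Omega_q$ up to area $2\mu$;
\item on the doubled square, $f$ is within $\eps's_i$ of an affine function of
slope $a_i$;
\item $\sum_is_i^2J_i\le2$ and
$\sum_is_i^2\psi_\theta(a_i)\le\int\psi_\theta(\nabla f)+C\mu$.
\end{itemize}
Let $Q_i$ be a box approximating $nS_i$. A configuration is monotone in each
variable. Hence, if $\eps$ is small and $n$ is large, every competitor $H$ for
$U_n(f,\eps)$ satisfies $|H-L_i|\le3\eps'ns_i$ on $Q_i$, where $L_i$ is affine
with slope $a_i$.

Let $\chi_i:Q_i\to[0,1]$ vanish on the boundary, equal $1$ on a concentric box
$Q_i'$ of relative side $1-\mu$, and have Lipschitz constant $C/(\mu ns_i)$.
Put
\[
 H_i=L_i+(1-\mu)\chi_i(H-L_i).
\]
The increments of $H_i$ are convex combinations of those of $L_i$ and $H$,
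with weight at least $\mu$ on $L_i$, plus an error $C\eps'/\mu=Cc_0\mu$ per
unit length. Since $a_i\in K_0$, the function $H_i$ is a configuration if
$c_0$ is small. Thus $W_{Q_i}(H_i)\le Y_{Q_i}(a_i)$.

The integrand of $W(H)-\sum_iW_{Q_i}(H_i)$ equals $\mu(\eta-\rho_i)$ on
$Q_i'$. It is bounded by $1$ on the remaining set $A$, and $|A|\le C\mu n^2$.
Therefore
\[
 U_n(f,\eps)\le\sum_iY_{Q_i}(a_i)+Z_A+\mu Z_{\Omega^n}.
\]
The sum has pressure at most $\sum_i|Q_i|\psi_\theta(a_i)$. By
Lemmas~\ref{lem:gauss}(b) and~\ref{lem:small}, the last two terms change the
pressure by at most $C\mu^{1/3}n^2$. Take $\mu$ small.
\end{proof}

\begin{proof}[Completion of the proof of Theorem~\ref{thm:I}]
Fix $\mu,\delta>0$. The set $\mathcal B=(1-\mu)\A_q+\mu f^*$ is compact and
convex, and it lies in $\A_q^\circ$. By Lemma~\ref{lem:local} and a finite
subcover, there is a single $\eps>0$ with
\begin{equation}\label{eq:unif}
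 \limsup_n\ \sup_{f\in\mathcal B}n^{-2}\Pp_\theta(U_n(f,\eps))\le\Psi_q(\theta)+\delta.
\end{equation}
Let $f_1,\dots,f_M$ be an $\eps/2$-net of $\mathcal B$, and put
$H^*(nt,j)=nf^*(t,jb/b_n)$. The functions $f^H$ with
$H\in\mathcal C_n(q^{(n)})$ are precompact in $L^1$, and their limit points as
$n\to\infty$ lie in $\A_q$. So for large $n$ each configuration
$(1-\mu)H+\mu H^*$ is a competitor for some $U_n(f_i,\eps)$. Hence
\[
 h_n\le\max_iU_n(f_i,\eps)+\mu Z_{\Omega^n}.
\]
Convex combinations of configurations are configurations, and the weight is
linear. For every probability vector $w$ this gives
\[
 \sum_iw_iU_n(f_i,\eps)\le U_n\Bigl(\sum_iw_if_i,\eps\Bigr).
\]
Apply Lemma~\ref{lem:gauss}(c), whose error term is $O(n)$, and then
\eqref{eq:unif} and Lemma~\ref{lem:gauss}(b). We obtain
$\limsup n^{-2}\Pp_\theta(h_n)\le\Psi_q(\theta)+\delta+C\mu$.
\end{proof}

\part{The Gaussian limit}

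\section{Terminology and the main theorem}

For $a,a'\in K$, with both optimizations taken in the same square, put
\begin{equation}\label{eq:c}
 c_R(a,a')=R^{-2}\Cov(Y_R(a),Y_R(a')),\qquad c(a,a')=\lim_{R\to\infty}c_R(a,a').
\end{equation}

\begin{theorem}[Main theorem of Part~II]\label{thm:II}
As $\theta\to0$, locally uniformly in $a=(J,\rho)\in K^\circ$,
\[
 \boxed{\quad\psi_\theta(a)=\sigma(a)+\tfrac12\theta\,v(\rho)+o(\theta).\quad}
\]
The limit in \eqref{eq:c} exists. It is continuous at every pair of slopes
that are liquid or frozen, and $c(a,a)=v(\rho)$ for such slopes.
\end{theorem}

Section~\ref{sec:tension} identifies $\psi_0$. Section~\ref{sec:diff} proves
the expansion with an unidentified coefficient $\bar v$, which is enough for
the central limit theorem in Section~\ref{sec:clt}. In
Section~\ref{sec:variance} we show that $\bar v=v$.

\section{The surface tension}\label{sec:tension}

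\subsection{An upper bound from a stationary tableau}

\begin{proposition}\label{prop:upper}
On $K^\circ$ we have $\psi_0\le\sigma$.
\end{proposition}

\begin{proof}
Fix integers $0<k<N$ and $s\ge1$. Let $\mathbf w=w_1\cdots w_L$ be a word in
$\{1,\dots,N\}$, and let $I\le I'$ be $k$-subsets. Define
$M_{\mathbf w}(I,I')$ as the largest value of $\#\{l:w_l\in I_l\}$ over chains
$I\le I_1\le\dots\le I_L\le I'$. This number depends only on the Knuth class
of $\mathbf w$ \cite{JK}. Let $I_-$ and $I_+$ be the least and greatest
$k$-subsets, and put $S_{\mathbf w}(I)=M_{\mathbf w}(I_-,I)$. This is
nondecreasing in $I$. By Greene's theorem, $S_{\mathbf w}(I_+)$ is the number
of boxes in the first $k$ rows of the tableau of $\mathbf w$.

Let $\mathcal T$ be the set of semistandard tableaux of rectangular shape
$(s^k)$ in this alphabet. By the Pieri rules \cite{Ful}, the products $Py$,
with $P\in\mathcal T$ and $y$ a letter, list once each tableau of shape
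$(s+1,s^{k-1})$ or $(s^k,1)$. So do the products $y'P'$. Knuth equivalence
$Py\equiv y'P'$ therefore defines a bijection $(P,y)\mapsto(y',P')$. Put $e=1$
if the product has the first shape, and $e=0$ otherwise. For uniform $(P,y)$
the tableau $P'$ is uniform, and the hook-content formula gives
\begin{equation}\label{eq:energy}
 \E e=\frac{k(N+s)}{N(k+s)}.
\end{equation}

We need two inequalities. The first is
\begin{equation}\label{eq:carrier}
 S_P(I)+\1_{\{y\in I\}}\le S_{Py}(I)=S_{y'P'}(I)\le S_{P'}(I)+e.
\end{equation}
To prove the last step, take the componentwise minimum and maximum of two
chains. This preserves their total score, so for $I'\le I$,
\[
 M_{P'}(I',I)+M_{P'}(I_-,I_+)\le M_{P'}(I_-,I)+M_{P'}(I',I_+).
\]
Add $S_{y'}(I')$ and maximize over $I'$. The result is
$S_{y'P'}(I)\le S_{P'}(I)+S_{y'P'}(I_+)-S_{P'}(I_+)$, and the last difference
equals $e$.

The second inequality says that, if $N\in I$ and $1\notin I$, then
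\begin{equation}\label{eq:wrap}
 S_P\bigl((I\setminus\{N\})\cup\{1\}\bigr)\ge S_P(I)-s.
\end{equation}
Indeed, in each set of an optimal chain, delete the largest element and then
add the smallest absent one. Both operations preserve the order. The letters
lost form a weakly increasing subword of $P$, so there are at most $s$ of
them.

Now take independent uniform letters $y_1,\dots,y_L$ and an independent
uniform $P_0\in\mathcal T$. Define $P_l$ and $e_l$ by applying the bijection
to $(P_{l-1},y_l)$. Every $P_l$ is uniform and independent of $y_{l+1}$.
Consider $k$ particles on the cycle $\Z/N$, which may step to vacant sites in
the increasing direction between letters. Let $\Gamma$ count the letters that
arrive at an occupied site, and let $w$ count the steps from $N$ to $1$.
Iterating \eqref{eq:carrier} and \eqref{eq:wrap} gives, for every trajectory,
\begin{equation}\label{eq:traj}
 \Gamma-sw\le ks+\sum_{l\le L}e_l.
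\end{equation}

Fix $p,t>0$, and take $L=\lfloor Nt/\eps^2\rfloor$ and
$s=\lceil Np/\eps\rceil$. As $\eps\to0$, the centered letter counts,
multiplied by $\eps$, converge to the processes $B_j-N^{-1}\sum_iB_i$ on
$[0,t]$. An integer configuration $H$ on $Q=[0,t]\times\{0,\dots,N\}$ with
$H(\cdot,0)-H(\cdot,N)=k$ is a trajectory of the above kind, and $w(H)$ is the
total increase of $H(\cdot,0)$. For each such $H$, the variable
$\eps(\Gamma-kL/N)$ converges to $W_Q(H)$ minus a centered variable that does
not depend on $H$. We apply Fatou's lemma, using a constant trajectory as a
uniformly integrable lower bound. Then \eqref{eq:energy} and \eqref{eq:traj}
give
\[
 \E\sup_H\bigl[W_Q(H)-Np\,w(H)\bigr]\le Nkp+t\,\frac{k(N-k)}{Np}.
\]
By \eqref{eq:floor}, a competitor for $Y_Q(J,k/N)$ is an average of such
configurations with $w\le Jt+1$. Divide by $Nt$. Let $t\to\infty$, and then
let $N\to\infty$ with $k/N=\rho$ fixed. This gives
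$\psi_0(J,\rho)\le pJ+\rho(1-\rho)/p$ for rational $\rho$. Minimize over $p$
and use continuity.
\end{proof}

\subsection{The maximizing profile}

\begin{proposition}\label{prop:max}
For regular $q$, the functional $\mathcal S$ has a unique maximizer $f_q$ in
$\A_q$, and $\sup_{\A_q^\circ}\mathcal S=\mathcal S(f_q)$. Almost everywhere,
$\nabla f_q$ is liquid or frozen. Along any maximizing sequence the density
converges in measure to $\rho_q$, and the slope converges in measure to
$\nabla f_q$ on the liquid set.
\end{proposition}

\begin{proof}
The integrand $\sigma$ is concave, continuous and sublinear in $J$. So
$\mathcal S$ is concave and upper semicontinuous on $\A_q$, by the
semicontinuity theorem for convex functionals of measures
\cite[Theorem~2.34]{AFP}. Let $f$ be a maximizer, and put
$f_\mu=(1-\mu)f+\mu f^*\in\A_q^\circ$. Everywhere
$\sigma(\nabla f_\mu)\ge(1-\mu)\sigma(\nabla f)$, which proves the claim about
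$\A_q^\circ$. At a point where $\nabla f$ is neither liquid nor frozen, we
have $\sigma(\nabla f)=0$, while $\sigma(\nabla f_\mu)$ is at least a positive
multiple of $\sqrt\mu$. If such points had positive area, then
$\mathcal S(f_\mu)>\mathcal S(f)$ for small $\mu$. Hence they form a null set.

Let $f_\nu$ be a maximizing sequence. The function
\[
 \gamma(a,a')=\sigma\Bigl(\frac{a+a'}2\Bigr)-\frac{\sigma(a)+\sigma(a')}2
\]
is nonnegative, and $\int\gamma(\nabla f,\nabla f_\nu)\to0$. Since $\sigma$ is
strictly concave on $K^\circ$ and $\gamma(a,\cdot)$ is nondecreasing along
rays from $a$, for liquid $a$ the function $\gamma(a,\cdot)$ is bounded below
outside each neighborhood of $a$. So $\nabla f_\nu\to\nabla f$ in measure on
the liquid set of $f$.

In particular, two maximizers have the same slope wherever either is liquid.
If they had different frozen slopes on a set of positive area, their average
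would be a maximizer with slope $(0,\frac12)$ there, which we have excluded.
The density determines the profile, so the maximizer is unique. By compactness
$f_\nu\to f_q$ in $L^1$, and the densities converge weakly. Where
$\rho_q\in\{0,1\}$, weak convergence of $[0,1]$-valued functions implies
convergence in measure.
\end{proof}

\subsection{The eigenvalue problem in closed form}

Take $d=1$, $\ell_1=1$ and $q=(0,1-\kappa,\kappa)$. Then $h_n$ has the law of
the sum $\Sigma_k(X)$ of the $k\sim\kappa n$ largest eigenvalues of
$X=\sqrt nM$. Put $\mathsf N(\beta)=(\beta-\sin\beta\cos\beta)/\pi$, and define
angles $\alpha,\beta,\gamma\in(0,\pi)$ by
\[
 \kappa=\mathsf N(\alpha),\qquad t=\mathsf N(\beta),\qquad x=\mathsf N(\gamma).
\]
Thus $dt\,dx=4\pi^{-2}\sin^2\beta\sin^2\gamma\,d\beta\,d\gamma$. By the
semicircle law,
\begin{equation}\label{eq:semicircle}
 \Psi_q(0)=\int_0^\alpha2\cos s\,d\mathsf N(s)=\frac4{3\pi}\sin^3\alpha.
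\end{equation}
Set
\[
 u=\frac{\cos\alpha-\cos\beta\cos\gamma}{\sin\beta\sin\gamma},\qquad
 p=\frac{\sin\beta}{\sin\gamma},\qquad m=\frac up.
\]
Define $\varphi\in[0,\pi]$ by letting $\cos\varphi$ be the point of $[-1,1]$
nearest to $u$. When $|u|<1$, there is a spherical triangle with sides
$\alpha,\beta,\gamma$, and $\varphi$ is its angle opposite $\alpha$.

\begin{lemma}\label{lem:explicit}
For this $q$, the maximizer $f_q$ has slope
\[
 J=\frac{\sin^2\varphi}{4p^2},\qquad\rho=\sin^2\frac\varphi2,
\]
and $\mathcal S(f_q)=\frac4{3\pi}\sin^3\alpha$.
\end{lemma}

\begin{proof}
We have $\partial_\beta u=\cot\gamma-u\cot\beta$ and
$\partial_\gamma(u\sin\gamma)=\cot\beta\sin\gamma$. Hence
\[
 \partial_\gamma\bigl[(1-u^2)\sin^2\gamma\bigr]=2\sin^2\gamma\,\partial_\beta u.
\]
Where $|u|<1$ this is the equation $\partial_t\rho+\partial_xJ=0$. The
equation is trivial where $|u|>1$, and both $\rho$ and $J$ are locally
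Lipschitz, so it holds in distributions. The current vanishes as $x\to0$ and
as $x\to1$, and $\rho\to\1_{\{x<\kappa\}}$ as $t\to0$. Therefore
$f(t,x)=\int_x^1\rho(t,y)\,dy$ is a profile with slope $(J,\rho)$.

For $(J',\rho')\in K$ we have $\sigma(J',\rho')\le pJ'+\rho'(1-\rho')/p$, with
equality at $(J,\rho)$. Also, $\rho'(1-\rho')/p-m\rho'$ is maximized over
$[0,1]$ at $\rho'=\rho$. So $(p,m)$ is a supergradient of $\sigma$ at
$(J,\rho)$. Furthermore
\[
 \partial_tp=\partial_xm=\frac{\pi\cos\beta}{2\sin^2\beta\sin\gamma}.
\]
This function and $m$ are integrable for $dt\,dx$. Let $f+g$ be another
profile. The singular part of its time derivative is a positive measure, so
\[
 \mathcal S(f+g)-\mathcal S(f)\le\int p\,\partial_tg-\int m\,\partial_xg
 =\int(\partial_xm-\partial_tp)\,g=0.
\]
There are no boundary terms, because $p=0$ at $t=0,1$ and $g=0$ at $x=0,1$.
Thus $f=f_q$.

Finally, $\sigma(J,\rho)=\sin^2\varphi/(2p)$ and
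\[
 \sin^2\varphi\sin^2\beta\sin^2\gamma
 =\bigl[\sin^2\alpha\sin^2\beta-(\cos\gamma-\cos\alpha\cos\beta)^2\bigr]_+.
\]
Integrating first in $\cos\gamma$ gives
$\mathcal S(f)=\frac2{\pi^2}\cdot\frac43\sin^3\alpha\int_0^\pi\sin^2\beta\,d\beta
=\frac4{3\pi}\sin^3\alpha$.
\end{proof}

\begin{proposition}\label{prop:tension}
We have $\psi_0=\sigma$ on $K$.
\end{proposition}

\begin{proof}
Both functions vanish off $K^\circ$. Take $\alpha=\pi/2$, so that
$u=-\cot\beta\cot\gamma$. By \eqref{eq:semicircle} and
Lemma~\ref{lem:explicit}, there are $f_\nu\in\A_q^\circ$ with
$\int\psi_0(\nabla f_\nu)\to\mathcal S(f_q)$. Since $\psi_0\le\sigma$, this
sequence is maximizing for $\mathcal S$, and
$\int(\sigma-\psi_0)(\nabla f_\nu)\to0$. By Proposition~\ref{prop:max} and
continuity, $\psi_0=\sigma$ at every liquid slope of $f_q$. These slopes
realize every density in $(0,1)$, and \eqref{eq:scaling} gives all currents.
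\end{proof}

Theorem~\ref{thm:I}(iii) and Propositions~\ref{prop:max}
and~\ref{prop:tension} prove Theorem~\ref{thm:main}(i).

\section{Differentiability of the local pressure}\label{sec:diff}

\begin{lemma}\label{lem:gue}
Let $k=\lfloor n/2\rfloor$ and $0<\theta<\frac12$. Then
\[
 \limsup_nn^{-2}\Rr_\theta(\Sigma_k(X))\le C\theta^2\log(1/\theta).
\]
\end{lemma}

\begin{proof}
The pressure depends only on the law, so we may regard $\Sigma_k(\sqrt nM)$ as
a function of the standard Gaussian vector $M$. Its gradient is $\sqrt n$
times an orthogonal projection. Take the optimal control in the first line of
\eqref{eq:control}, and use it as a trial control in the second line. The
quadratic costs cancel, and we get
\[
 \Rr_\theta(\Sigma_k(X))\le\E\bigl[\Sigma_k(X+\xi)+\Sigma_k(X-\xi)-2\Sigma_k(X)\bigr]
\]
for a random Hermitian matrix $\xi$ with $\|\xi\|_{\rm op}\le\theta n$.

Let $\mathbf v_i$ be orthonormal eigenvectors of $X$, and let $P$ project onto
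the first $k$ of them. For any orthogonal projection $P'$ of rank $k$, put
$y_i=\|(P-P')\mathbf v_i\|\le1$. Then
\[
 \Tr\bigl((P-P')X\bigr)=\sum_i|\lambda_i-\lambda_k|\,y_i^2,\qquad
 \bigl|\Tr\bigl((P-P')\xi\bigr)\bigr|\le\theta n\sum_iy_i.
\]
Since $\Sigma_k(X\pm\xi)=\max_{P'}\Tr(P'(X\pm\xi))$, it follows that
\[
 \Sigma_k(X\pm\xi)-\Sigma_k(X)\mp\Tr(P\xi)
 \le\sum_i\min\Bigl\{\theta n,\frac{\theta^2n^2}{4|\lambda_i-\lambda_k|}\Bigr\}.
\]
Add the two inequalities. The empirical law of the $\lambda_i/n$ converges to
the semicircle law, which has bounded density, and $\lambda_k/n\to0$. Thus the
limit superior is at most $C\int_{-2}^2\min(\theta,\theta^2/|y|)\,dy$.
\end{proof}

\begin{proposition}\label{prop:diff}
There is a continuous function $\bar v$ on $[0,1]$, with
$|\bar v(\rho)-\rho^2|\le\rho(1-\rho)$, such that
$\psi_\theta(a)=\sigma(a)+\frac12\theta\bar v(\rho)+o(\theta)$ locally
uniformly on $K^\circ$.
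\end{proposition}

\begin{proof}
Put $r_\theta=\psi_\theta+\psi_{-\theta}-2\sigma$. By convexity in $\theta$,
it is nonnegative and nondecreasing in $\theta\ge0$. Let $q$ be the eigenvalue
problem with $\alpha=\pi/2$. For $f\in\A_q^\circ$, Theorem~\ref{thm:I}(iii)
and Lemma~\ref{lem:gue} give
\[
 \int r_\theta(\nabla f)\le\Psi_q(\theta)+\Psi_q(-\theta)-2\mathcal S(f)
 \le C\theta^2\log(1/\theta)+2\bigl(\mathcal S(f_q)-\mathcal S(f)\bigr).
\]
Take $f=(1-\mu)f_q+\mu f^*$ and let $\mu\to0$. By Fatou's lemma, the integral
of $r_\theta(\nabla f_q)$ over the liquid set is at most
$C\theta^2\log(1/\theta)$.

Let $I\subset(0,1)$ be a compact interval. Restrict that integral to the set
where $\pi/6\le\beta\le\pi/3$ and $\rho\in I$. There
$\rho=(1+\cot\beta\cot\gamma)/2$, so $(\beta,\rho)$ are smooth coordinates
with Jacobian bounded above and below. The current is also bounded above and
below. By \eqref{eq:scaling} and monotonicity in $\theta$, for small $\theta$,
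\begin{equation}\label{eq:average}
 \int_Ir_\theta(1,\rho)\,d\rho\le C_I\theta^2\log(1/\theta).
\end{equation}

We now pass from this average to a pointwise bound. The function
$\psi_\theta+\psi_{-\theta}$ is concave in $\rho$, the function $\sigma$ is
smooth on $K^\circ$, and $r_\theta\ge0$. So, whenever $\rho$ and $\rho+2y$ lie
in $I$,
\[
 r_\theta(1,\rho)\le r_\theta(1,\rho)+r_\theta(1,\rho+2y)
 \le2r_\theta(1,\rho+y)+C_Iy^2.
\]
Average over $|y|\le\theta^{2/3}$ and apply \eqref{eq:average}. We obtain
\[
 r_\theta(1,\rho)\le C\theta^{4/3}\log(1/\theta),
\]
locally uniformly in $\rho\in(0,1)$.

The convex function $\theta\mapsto\psi_\theta(1,\rho)$ is therefore
differentiable at $0$. Call its derivative $\frac12\bar v(\rho)$. The
difference quotients are continuous in $\rho$, and they differ from the
derivative by at most $r_{|\theta|}/|\theta|$. So $\bar v$ is continuous on
$(0,1)$. The bound on $\bar v$ follows from \eqref{eq:psibound}, and it gives
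a continuous extension to $[0,1]$. Scaling extends the expansion to all $J>0$.
\end{proof}

\section{The central limit theorem}\label{sec:clt}

\begin{lemma}\label{lem:global}
For every regular $q$, the function $\Psi_q$ is differentiable at $0$, with
$\Psi_q'(0)=\frac12\int\bar v(\rho_q)$.
\end{lemma}

\begin{proof}
Put $s_\theta=(\psi_\theta-\sigma)/\theta$, so that $|s_\theta|\le\frac12$.
Let $\theta_\nu\to0$, and let $f_\nu\in\A_q^\circ$ be any maximizing sequence
for $\mathcal S$. We claim that
\begin{equation}\label{eq:danskin}
 \int s_{\theta_\nu}(\nabla f_\nu)\longrightarrow\frac12\int\bar v(\rho_q).
\end{equation}
On the liquid set of $f_q$ the integrand converges in measure, by
Propositions~\ref{prop:max} and~\ref{prop:diff}. On the frozen set the density
converges in measure to $0$ or $1$, and \eqref{eq:psibound} applies. This
proves the claim.

Choose $f_\nu$ within $\theta_\nu^2$ of the supremum defining $\Psi_q(0)$.
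Then \eqref{eq:danskin} gives
\[
 \Psi_q(\theta_\nu)\ge\Psi_q(0)+\tfrac12\theta_\nu\int\bar v(\rho_q)+o(\theta_\nu).
\]
For the reverse inequality, choose $f_\nu$ within $\theta_\nu^2$ of the
supremum defining $\Psi_q(\theta_\nu)$. This sequence is also maximizing for
$\mathcal S$, because $s_\theta$ is bounded.
\end{proof}

\begin{lemma}\label{lem:c}
The limit $c$ in \eqref{eq:c} exists. It is continuous at every pair of slopes
that are liquid or frozen, and $c(a,a)=\bar v(\rho)$ for such slopes.
\end{lemma}

\begin{proof}
By \eqref{eq:split} and the Gaussian Poincar\'e inequality,
\begin{equation}\label{eq:cbound}
 |c_R(a,a')-\rho\rho'|\le\sqrt{\rho(1-\rho)\rho'(1-\rho')}.
\end{equation}
Moreover $c_R=\rho\rho'$ if either slope lies outside $K^\circ$. This settles
existence in that case. Once existence is known in general, \eqref{eq:cbound}
gives continuity whenever one of the slopes is frozen.

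Let $a$ be liquid. On a square of side $N$, the variable $V_R(L_a)$ is a
convex minorant of $Y_N(a)$. By \eqref{eq:touch},
\[
 \limsup_{N\to\infty}N^{-2}\Var\bigl(Y_N(a)-V_R(L_a)\bigr)
 \le\frac{12}\theta\bigl(r_\theta(a)+\sigma(a)-R^{-2}\E Y_R(a)\bigr).
\]
The concave functions $R^{-2}\E Y_R$ converge to $\sigma$ locally uniformly on
$K^\circ$. So the right side tends to zero locally uniformly, as $R\to\infty$
and then $\theta\to0$. By independence of the cells,
$N^{-2}\Cov(V_R(L_a),V_R(L_{a'}))\to c_R(a,a')$. Hence
$\limsup_N|c_N-c_R|\to0$ as $R\to\infty$, locally uniformly on
$K^\circ\times K^\circ$. The continuous functions $c_R$ therefore converge
locally uniformly. Finally, \eqref{eq:sandwich} and
Proposition~\ref{prop:diff} give $c(a,a)=\bar v(\rho)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
For each of the finitely many points $q$, apply Lemma~\ref{lem:recover} to
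$f_q$. Write $g_\nu^q$ for the resulting profiles, and put
$V^q=V_R(H_{\nu,n})$, using the same grid for all $q$. This is a convex
minorant of $h_n(q^{(n)})$. By \eqref{eq:touch} and Theorem~\ref{thm:I}(iii),
\begin{align*}
 \limsup_nn^{-2}\Var\bigl(h_n(q^{(n)})-V^q\bigr)
 \le{}&\frac{12}\theta\bigl(\Psi_q(\theta)+\Psi_q(-\theta)-2\Psi_q(0)\bigr)\\
 &+\frac{12}\theta\Bigl(\mathcal S(f_q)-\int R^{-2}\E Y_R(\nabla g^q_\nu)\Bigr).
\end{align*}
As $R\to\infty$ the last integral tends to $\mathcal S(g_\nu^q)$. As
$\nu\to\infty$ this tends to $\mathcal S(f_q)$, by Fatou's lemma and
maximality. The first term tends to zero with $\theta$, by
Lemma~\ref{lem:global}. Hence
\begin{equation}\label{eq:L2}
 \lim_{\nu\to\infty}\ \limsup_{R\to\infty}\ \limsup_{n\to\infty}\
 n^{-2}\Var\bigl(h_n(q^{(n)})-V^q\bigr)=0.
\end{equation}

Fix $\nu$ and $R$. The vector $(V^q)_q$ is a sum of $O(n^2)$ independent
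vectors, one for each cell, whose components are $R$-Lipschitz functions of
the noise. Their centered third moments are uniformly bounded. By Lyapunov's
theorem, the vector $n^{-1}(V^q-\E V^q)_q$ converges in law to a Gaussian
vector with covariances
\[
 \int c_R(\nabla g_\nu^q,\nabla g_\nu^{q'}).
\]
Let $R\to\infty$ and then $\nu\to\infty$. The slopes of $f_q$ and $f_{q'}$ are
liquid or frozen almost everywhere. So Lemma~\ref{lem:c} and bounded
convergence show that these covariances tend to \eqref{eq:cov}. Together with
\eqref{eq:L2}, this proves convergence in law. The variable $h_n(q^{(n)})/n$
is $\sqrt T$-Lipschitz in the noise, so its centered version has uniformly
sub-Gaussian tails. Hence all moments converge.
\end{proof}

In particular, for every regular $q$,
\begin{equation}\label{eq:vbar}
 n^{-2}\Var h_n(q^{(n)})\longrightarrow\int\bar v(\rho_q).
\end{equation}

\section{Evaluation of the variance density}\label{sec:variance}

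We return to the eigenvalue problem, now for all $\alpha\in(0,\pi)$. We
compute its variance from random matrix theory, check that $v$ reproduces the
answer, and show that no other function does.

\begin{lemma}\label{lem:V}
If $k/n\to\mathsf N(\alpha)$, then
\[
 n^{-2}\Var\Sigma_k(X)\longrightarrow
 V(\alpha):=\frac4{\pi^2}\int_0^\alpha s\sin^2s\,ds.
\]
\end{lemma}

\begin{proof}
Write $F(2\cos s)=\frac12a_0+\sum_{l\ge1}a_l\cos ls$. For a polynomial $F$,
the variance of $\Tr F(X/n)$ converges to $\frac14\sum_lla_l^2$ \cite{Joh}.
This quadratic form is at most
$\frac14\sum_ll^2a_l^2=\|F'\|^2_{L^2(\mu_{\rm sc})}$, where $\mu_{\rm sc}$ is
the semicircle law.

Now let $F(y)=(y-2\cos\alpha)_+$. For any polynomial $P$, the Poincar\'e
inequality gives
\[
 \Var\bigl(n^{-1}\Sigma_k(X)-\Tr P(X/n)\bigr)
 \le\frac1n\,\E\sum_i\bigl(\1_{\{i\le k\}}-P'(\lambda_i/n)\bigr)^2
 \longrightarrow\|F'-P'\|^2_{L^2(\mu_{\rm sc})}.
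\]
So the required limit is $\frac14\sum_lla_l^2$ for this $F$. It tends to zero
with $\alpha$. We have $a_l=O(l^{-2})$ and
$\partial_\alpha a_l=4\sin\alpha\sin(l\alpha)/(\pi l)$. By the formula for the
conjugate Fourier series, the derivative of the limit in $\alpha$ is
\[
 \frac{2\sin\alpha}\pi\sum_la_l\sin l\alpha
 =\frac{2\sin\alpha}{\pi^2}\int_0^\pi
   \frac{F(2\cos s)\sin\alpha}{\cos s-\cos\alpha}\,ds
 =\frac4{\pi^2}\alpha\sin^2\alpha.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:check}
For the density of Lemma~\ref{lem:explicit},
$\iint v(\rho)\,dt\,dx=V(\alpha)$.
\end{lemma}

\begin{proof}
Both sides tend to zero with $\alpha$. As a function of $u$, the quantity
$v(\rho)$ is Lipschitz. Its derivative is $-\varphi/\pi$ on $(-1,1)$ and zero
elsewhere. Hence
\[
 \frac d{d\alpha}\iint v(\rho)\,dt\,dx
 =\frac{4\sin\alpha}{\pi^3}\iint_{|u|<1}\varphi\,d(\cos\beta)\,d(\cos\gamma).
\]
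Fix an arc of length $\alpha$ on the equator of the unit sphere. The pairs
$(\beta,\gamma)$ with $|u|<1$ are the distances from a point $\omega$ of the
upper hemisphere to the ends of this arc, and $\varphi$ is the angle that the
arc subtends at $\omega$. The pair $(\cos\beta,\cos\gamma)$ is a linear image,
with Jacobian $\sin\alpha$, of the projection of $\omega$ to the equatorial
disk. Subtended angles are additive over adjacent arcs, and the whole equator
subtends $2\pi$. By rotation invariance, the average of $\varphi$ over the
disk is therefore $\alpha$. So the last double integral equals
$\pi\alpha\sin\alpha$, and the derivative equals $V'(\alpha)$.
\end{proof}

\begin{proof}[Completion of the proofs of Theorems~\ref{thm:II}
and~\ref{thm:main}]
Put $g(\varphi)=(\bar v-v)(\sin^2\frac\varphi2)$. This function is continuous
on $[0,\pi]$ and vanishes at both ends. By \eqref{eq:vbar} and the last two
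lemmas,
\[
 \iint g(\varphi)\,dt\,dx=0\qquad\text{for every }\alpha\in(0,\pi).
\]
Multiply by $\cos^l\alpha\sin\alpha$ and integrate over $\alpha$. For fixed
$\beta$ and $\gamma$, substitute
$\cos\alpha=\cos\beta\cos\gamma+\sin\beta\sin\gamma\cos\varphi$. This gives
$\int_0^\pi g(\varphi)P_l(\cos\varphi)\sin\varphi\,d\varphi=0$, where
\[
 P_l(y)=\int_0^\pi\!\!\int_0^\pi
 (\cos\beta\cos\gamma+y\sin\beta\sin\gamma)^l\sin^3\beta\sin^3\gamma\,d\beta\,d\gamma.
\]
The polynomial $P_l$ has degree exactly $l$, since its leading coefficient is
positive. Thus $g$ is orthogonal to all polynomials in $\cos\varphi$, and
$g=0$.

Proposition~\ref{prop:diff} and Lemma~\ref{lem:c} now give
Theorem~\ref{thm:II}, and \eqref{eq:vbar} gives \eqref{eq:var}. Finally,
$v(\rho)>0$ for $\rho>0$, and $\int\rho_q(t,x)\,dx=k_q(t)>0$. So the variance
is positive.
\end{proof}

\begin{remark}[Scope of the result]
Theorem~\ref{thm:main} concerns finite-dimensional distributions, centered at
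the exact means. We have evaluated $c$ on the diagonal. Off the diagonal it is
characterized by the limit \eqref{eq:c}, and we have not proved a closed
formula for it. The GUE hypothesis enters through the Brownian representation
of Step~I, so the argument does not cover hives with arbitrary prescribed
spectra.
\end{remark}

\end{document}
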